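\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cp}{\mathbb{C}\mathrm{P}^1}
\newcommand{\pslc}{\mathrm{PSL}_2(\mathbb{C})}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\title[The Riemann--Hilbert problem on a fixed surface]{Meromorphic projective structures, scalar equations\\ and the Riemann--Hilbert problem on a fixed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

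\begin{abstract}
Let $X$ be a compact Riemann surface of genus $g$ with $k+1$ marked points. We prove that every representation of the fundamental group of their complement in $\GL_r(\C)$ is the monodromy of a scalar differential equation that has no apparent singularities, is Fuchsian at $k$ of the points, and has Poincar\'e rank less than $70r^2(g+k)$ at the last one. The bound depends neither on the representation nor on the conformal structure, and linear growth in $g+k$ is necessary. For meromorphic projective structures we find the exact order of the pole needed at a general point to realize a generic monodromy: it is $3g+k$. A key step, based on the Borsuk--Ulam theorem, is that $X$ carries a meromorphic function of degree $O(g+k)$ whose critical values are all real.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g$, and fix a projective structure on it. A meromorphic quadratic differential $q$ on $X$ defines, in projective charts, the \textit{Schwarzian equation}
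\begin{equation}\label{schw}
u''+qu=0 .
\end{equation}
The ratio of two independent solutions is a locally injective map to $\cp$, defined on the universal cover of the complement of the poles. It is the developing map of a \textit{meromorphic projective structure}, and is equivariant under a \textit{monodromy} representation in $\pslc$.

The Riemann--Hilbert problem asks which representations occur. For closed surfaces it was solved by Gallo, Kapovich and Marden \cite{GKM}. Gupta and Mj \cite{GM1} described the structures with poles of order at least three by grafting, deduced that the monodromy map of Allegretti and Bridgeland \cite{AB} is a local homeomorphism, and raised the problem for punctured surfaces. It was answered in \cite{GM2}, and for regular singularities in \cite{FaG,GG}. In all of this work the surface is assembled from the representation, and its conformal structure cannot be chosen.

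In the classical form of the problem, Hilbert's twenty-first, the surface and the singular points are given in advance. Poincar\'e \cite{Poi} observed that Fuchsian scalar equations then depend on too few parameters. The usual remedy is to add \textit{apparent singularities}, where the coefficients have poles although the solutions are holomorphic. Their number is bounded in \cite{Oht}, and in \cite{GV} in the presence of irregular points. For \eqref{schw} they correspond to branch points of the developing map, so one no longer has a projective structure on the given surface. In this article we show that a single pole of bounded order supplies all the missing parameters.

Throughout, $p$ is a point of $X$, $A\subset X\setminus\{p\}$ is a set of $k$ points, $g+k\geq 1$, and
\[
X^\circ=X\setminus(A\cup\{p\}).
\]
A \textit{scalar equation of order $r$} is a differential operator from functions to $r$-differentials of the local form
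\begin{equation}\label{scalar}
y\longmapsto \big(y^{(r)}+c_1y^{(r-1)}+\dots+c_ry\big)\,dz^r
\end{equation}
with meromorphic coefficients. For an integer $s\geq1$, it has \textit{Poincar\'e rank less than $s$} at a point if each $c_j$ has a pole of order at most $js$ there. For $s=1$ this says that it is \textit{Fuchsian} at the point.

We prove the following.

\begin{thm}[Riemann--Hilbert problem on a fixed surface]\label{thm1}
Let $r\geq 2$. Every representation $\rho:\pi_1(X^\circ)\to \GL_r(\C)$ is the monodromy of infinitely many scalar equations of order $r$ that have holomorphic coefficients on $X^\circ$, are Fuchsian at the points of $A$, and have Poincar\'e rank less than $70r^2(g+k)$ at $p$.
\end{thm}

\noindent\textit{Remark.} There is no hypothesis on $\rho$ or on $(X,A,p)$. The growth in $g+k$ cannot be improved. Indeed, equations as in the theorem with Poincar\'e rank less than $s$ at $p$ depend on $\frac{r(r+1)}2(2g-2+k+s)-r(g-1)$ parameters, and conjugacy classes of representations on at least $r^2(2g+k-1)+1$. So one needs $s\geq (2rg+(r-1)k)/(r+1)$.

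\medskip

For projective structures we can say more. Let $Q_N$ be the space of quadratic differentials that are holomorphic on $X^\circ$, with at most double poles on $A$ and a pole of order at most $N$ at $p$.

\begin{thm}\label{thm2}
Consider the representations $\pi_1(X^\circ)\to\pslc$ that are monodromies of \eqref{schw} with $q\in Q_N$.
\begin{itemize}
\item[(a)] If $k=0$ and $N=32g$, every representation occurs.
\item[(b)] Suppose $2g-2+k>0$. Let $N=4g+k$, or let $N=3g+k$ and suppose that $p$ avoids a certain finite set depending only on $(X,A)$. Then a non-empty Zariski-open set of representations occurs, and so does every faithful representation.
\item[(c)] Suppose $2g-2+k>0$ and $N<3g+k$. Then only a set of measure zero occurs.
\end{itemize}
\end{thm}

Thus Poincar\'e's count of parameters gives exactly the right answer for generic monodromy. For example, given any $k\geq4$ distinct points $a_i\in\C$, a generic monodromy on their complement is realized by
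\[
q=\sum_{i=1}^k\Big(\frac{\alpha_i}{(z-a_i)^2}+\frac{\beta_i}{z-a_i}\Big)+\big(\text{a polynomial of degree at most }k-4\big),
\]
and the degree cannot be lowered. We make no claim that the constants $32$ and $70r^2$ are sharp, and we do not determine the exact threshold for $r\geq 3$.

The closest earlier results that we know concern monodromy by translations. Gunning and Narasimhan \cite{GN} immersed every open Riemann surface in $\C$, and Kusunoki and Sainouchi \cite{KS} found nowhere vanishing $1$-forms with given periods. Forstneri\v{c} and Ohsawa \cite{FO} showed that on $X\setminus\{p\}$ these can be taken of finite order at $p$, which makes the Schwarzian derivative meromorphic. Their proof uses Mergelyan approximation and gives no bound on the order.

Our equations contain a large parameter, and we compute their monodromy along a graph on which the solutions oscillate. The difficulty is to find, on an arbitrary surface and with a bounded pole, a graph that can carry every representation. It is provided by the next result.

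\begin{thm}\label{thm3}
There is a non-constant meromorphic function $F$ on $X$ of degree at most $14g+4k$, vanishing on $A$ and with no pole other than $p$, such that
\begin{itemize}
\item[(a)] all finite critical values of $F$ are real, and
\item[(b)] every component of $\{\Re F\neq0\}\subset X\setminus\{p\}$ is simply connected.
\end{itemize}
\end{thm}

Critical values can be made real one at a time by composing with real quadratic polynomials, in the manner of Belyi, but the degree then grows exponentially. In \S3 we use the Borsuk--Ulam theorem instead. The idea of stratifying a space of functions by the topology of their nodal domains is taken from S\'evennec's work on multiplicities of eigenvalues \cite{Sev}.

In \S4 we find the limit of the monodromy as the parameter grows, by an argument of Liouville--Green type. Theorem \ref{thm1} is proved in \S5 and Theorem \ref{thm2} in \S6. For $r=2$ the limit is an instance of the relation between WKB asymptotics and the coordinates of Fock and Goncharov \cite{FG}, found by Gaiotto, Moore and Neitzke \cite{GMN} and developed in \cite{IN,All}.

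\section{Background}

\subsection{Normalized equations}
Let $K$ be the canonical bundle of $X$, and fix a square root $K^{1/2}$. Since $H^1(X,K(p))=0$, there is a connection $\nabla$ on $K^{1/2}$ that is holomorphic except for at most a simple pole at $p$. We also write $\nabla$ for the induced connections on the powers of $K^{1/2}$.

A \textit{normalized equation} of order $r$ is a meromorphic operator $K^{(1-r)/2}\to K^{(1+r)/2}$ of the local form $\partial^r+c_2\partial^{r-2}+\dots+c_r$. Its Wronskians are constant, so its monodromy lies in $\SL_r(\C)$. The difference of two normalized equations can be written uniquely as $\sum_{j=2}^r\phi_j\nabla^{r-j}$, where $\phi_j$ is a meromorphic $j$-differential.

The fixed projective structure gives a holomorphic normalized equation $D$ of order two, and \eqref{schw} is $D+q$. The products of $r-1$ solutions of $D+q$ span the solutions of a normalized equation $\Sym^{r-1}(D+q)$ of order $r$. If $D+q=\partial^2+Q$ in some coordinate, the coefficient $c_j$ of this equation is a universal polynomial in $Q,Q',Q'',\dots$ of weight $j$, where $Q^{(i)}$ has weight $i+2$.

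We shall need $1$-forms with prescribed integrals.

\begin{lem}\label{periods}
\emph{(a)} Every class in $H^1(X^\circ,\C)$ is represented by a holomorphic $1$-form on $X^\circ$ with at most simple poles on $A$ and a pole of order at most $2g+1$ at $p$.

\emph{(b)} Let $\Gamma$ be a finite graph with $\nu$ vertices that is a deformation retract of $X\setminus\{p\}$. Then there is a holomorphic $1$-form on $X\setminus\{p\}$, with a pole of order at most $2g+\nu$ at $p$, having any prescribed integrals over the edges of $\Gamma$.
\end{lem}

\begin{proof}
By Riemann--Roch the forms in (a) make up a space of dimension $3g+k$. The exact ones are the $df$ with $f\in H^0(X,\mathcal O(2gp))$, a space of dimension $g$. The quotient has dimension $2g+k$, as required. For (b), use (a) with $A=\emptyset$ to obtain the correct integrals over cycles. Then add $df$, where $f\in H^0(X,\mathcal O((2g-1+\nu)p))$ has suitable values at the vertices; by Riemann--Roch these values can be prescribed.
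\end{proof}

\subsection{Subdominant solutions}\label{subdom}
Let $m\geq1$ and $\kappa=(m+2)/2$, and consider
\begin{equation}\label{model}
u''+\kappa^2\zeta^m u=0 .
\end{equation}
The following facts are in Sibuya's book \cite{Sib}; see also \S4.1 and \S5.1 of \cite{GM1}. The rays $\zeta^{m+2}>0$ cut the plane into $m+2$ sectors. In each sector the decaying solutions form a line, the \textit{subdominant line}. Adjacent sectors have different lines, and at least three different lines occur. On each ray take $\xi=|\zeta|^\kappa$ as coordinate, regarding $u$ as a section of $K^{-1/2}$. There are then unique solutions $u_\pm=e^{\pm i\xi}+o(1)$. The solution $u_+$ is subdominant to the left of the outgoing ray, and $u_-$ to its right.

In particular, \textit{for $m=1$ and $m=2$ the subdominant lines are pairwise distinct}. For $m=2$ this is because the symmetry $\zeta\mapsto i\zeta$ permutes them cyclically: if two opposite lines agreed, so would the other two.

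\subsection{Two topological lemmas}
Let $V$ be a finite-dimensional real vector space, and let $S=-S$ be a subset of $V\setminus\{0\}$. Its \textit{index} $\ind S$, or Krasnosel'skii genus, is the least $n$ for which there is a continuous odd map $S\to\R^n\setminus\{0\}$.

\begin{lem}\label{BU}
We have $\ind(V\setminus\{0\})=\dim V$. If $S_1,\dots,S_m$ are symmetric and locally closed, then $\ind\bigcup S_j\leq\sum\ind S_j$.
\end{lem}

\begin{proof}
The first statement is the Borsuk--Ulam theorem. For the second, $S_j$ is closed in a symmetric open set $U_j\subset V\setminus\{0\}$. Take an odd map from $S_j$ to the unit sphere of $\R^{\ind S_j}$, and extend it to a bounded odd map on $U_j$ by Tietze's theorem. Multiplying by the distance to $V\setminus U_j$ gives a continuous odd map on $V$ without zeros on $S_j$. Together these maps have no common zero on the union.
\end{proof}

\begin{lem}\label{stable}
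Let $f_n:U\to M$ be holomorphic maps of complex manifolds converging locally uniformly to $f$, and let $x\in U$. Suppose that $f$ is a submersion at $x$, or that $\dim U=\dim M$ and $x$ is isolated in its fiber. Then for large $n$ there are points $x_n\to x$ with $f_n(x_n)=f(x)$.
\end{lem}

\begin{proof}
The first case reduces to the second by restricting to a transversal of the fiber. In the second, the local degree of $f$ at $x$ is positive, and the degree on a small ball persists under perturbation.
\end{proof}

\section{Functions with real critical values}

In this section we prove Theorem \ref{thm3}. Put $d=14g+4k$ and pick a point $a_0\in X^\circ$. Let $V$ be the space of functions in $H^0(X,\mathcal O(dp))$ that vanish on $A\cup\{a_0\}$. By Riemann--Roch,
\begin{equation}\label{dimV}
\dim_\R V\geq 2(d-g-k).
\end{equation}
Every $F\in V\setminus\{0\}$ is non-constant, and so is a proper map $X\setminus\{p\}\to\C$. By Riemann--Hurwitz this map has at most $b=d+2g-1$ critical points, counted with multiplicity. We shall bound the index of the set where (a) or (b) fails.

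\subsection{Non-real critical values}
Let $n_\pm(F)$ be the number of critical points at which $\pm\Im F>0$. For $1\leq j\leq b$ let
\[
S_j=\{F\in V\setminus\{0\}: n_+(F)+n_-(F)=j\}.
\]
By Hurwitz's theorem $n_+$ and $n_-$ are lower semicontinuous. Hence $S_j$ is locally closed, and $n_\pm$ are locally constant on it.

\begin{lem}\label{Sj}
We have $\ind S_j\leq2$, and $\ind S_j\leq 1$ if $j$ is odd.
\end{lem}

\begin{proof}
If $j$ is odd, $n_+-n_-$ is a continuous odd function without zeros. In general we use the order in which the components of $\{\Im F\neq0\}$ arrive at $p$.

An \textit{end} of $F$ is the germ at $p$ of an arc that $F$ maps onto a ray $\pm i[R,\infty)$; its \textit{sign} is the sign of that ray. Call the end \textit{active} if the component of $\{\Im F\neq0\}$ containing it contains a critical point. Every $F\in S_j$ has an active end. Lift the active ends to the universal cover of a punctured disk about $p$, and order the lifts by increasing argument. We obtain a signed ordered set $\mathcal E(F)$, order-isomorphic to $\Z$. Note that $\mathcal E(-F)$ is the same ordered set with all signs reversed.

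\medskip
\textit{Claim. The signed ordered sets $\mathcal E(F)$ form a locally trivial family over $S_j$.}

\textit{Proof of claim.} Fix $F\in S_j$. Choose a closed round disk $\Delta$ in the upper half-plane, centered on the imaginary axis, so that the interior of $\Delta\cup(-\Delta)$ contains all non-real critical values of $F$. We may assume that its top point $iR$ has larger modulus than all critical values of $F$.

Let $G\in S_j$ be close to $F$. Each component of $F^{-1}(\pm\Delta)$ is compact with smooth boundary. It therefore moves continuously to a component of $G^{-1}(\pm\Delta)$ of the same degree, with the same number of critical points. This accounts for all $j$ critical points of $G$ with non-real value. If $\deg G>\deg F$, there are further components of $G^{-1}(\pm\Delta)$ near $p$, but they contain no critical point.

Now $G$ is an unbranched covering over the complement of $\pm\Delta$ in its half-plane. So each component of $\{\Im G\neq0\}$ contains exactly one component of $G^{-1}(\pm\Delta)$. It follows that the active ends of $G$ are given by the lifts of $\pm i[R,\infty)$ that start in components containing critical points. Their starting points move continuously with $G$, and this matches them with the active ends of $F$, preserving signs.

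It remains to check the order. The curve $C=\{|F|=2R\}$ bounds a disk about $p$. For $G$ close to $F$, the part of each active arc on which $|G|\leq3R$ is $C^1$-close to the corresponding arc of $F$, so it crosses $C$ exactly once. The rest of the arc stays in the disk, since $|G|<3R$ outside it. Disjoint arcs from $C$ to $p$ have their lifts ordered in the same way as their initial points. So the order is preserved. These local identifications are defined by continuous motion of compact parts of the arcs, and hence are compatible with one another. This proves the claim.

\medskip
Thus $\widehat S=\{(F,x):F\in S_j,\ x\in\mathcal E(F)\}$ is a principal $\Z$-bundle over $S_j$, where $1\in\Z$ sends $x$ to its successor. The involution $(F,x)\mapsto(-F,x)$ commutes with this action. A partition of unity on $S_j/\pm$ therefore gives a continuous function $h:\widehat S\to\R$ with
\[
h(-F,x)=h(F,x),\qquad h(F,x+1)=h(F,x)+1 .
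\]
For $c\in\{0,\frac12\}$ let $U_c$ be the set of $F\in S_j$ for which some $x$ has $c<h(F,x)<c+1$. This $x$ is unique, and its sign is a locally constant odd function on $U_c$. The two symmetric sets $U_c$ are open in $S_j$ and cover it, so $\ind S_j\leq2$ by Lemma \ref{BU}.
\end{proof}

\subsection{Loops in nodal domains}
Let $\Omega_\pm(F)=\{\pm\Re F>0\}\subset X\setminus\{p\}$. The complement of $\Omega_+\sqcup\Omega_-$ is $F^{-1}(i\R)$, which has no compact component because $F$ is proper and open. By Poincar\'e--Lefschetz duality, the map
\[
H_1(\Omega_+,\R)\oplus H_1(\Omega_-,\R)\longrightarrow H_1(X\setminus\{p\},\R)\cong\R^{2g}
\]
is therefore injective. Let $H_\pm(F)$ be the images of the two summands. For $1\leq j\leq2g$ let $W_j$ be the set of $F\in V\setminus\{0\}$ with $\dim H_+(F)+\dim H_-(F)=j$.

\begin{lem}\label{Wj}
The set $W_j$ is locally closed, and $\ind W_j\leq1$.
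\end{lem}

\begin{proof}
A cycle in $\Omega_\pm(F)$ lies in $\Omega_\pm(G)$ for $G$ near $F$, so $H_\pm(F)\subset H_\pm(G)$. Hence $W_j$ is locally closed, and $H_\pm$ are locally constant on it. These two subspaces are different, as they meet trivially and are not both zero. They are exchanged by $F\mapsto-F$. Fix any total order on the set of subspaces of $\R^{2g}$. The function that equals $1$ where $H_+>H_-$ and $-1$ elsewhere is locally constant and odd on $W_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
A non-zero $F\in V$ that lies in no $S_j$ and no $W_j$ satisfies (a) and (b). If there were no such $F$, then \eqref{dimV} and Lemmas \ref{BU}, \ref{Sj} and \ref{Wj} would give
\[
2(d-g-k)\leq\tfrac32(d+2g-1)+2g .
\]
This says $d\leq 14g+4k-3$, which is false.
\end{proof}

\noindent\textit{Remark.} For such an $F$, each component of $\{\Im F\neq0\}$ is mapped biholomorphically onto a half-plane. We call these components the \textit{sheets} of $F$. The graph $F^{-1}(\R)$ is a deformation retract of $X\setminus\{p\}$, and it remains one when its unbounded edges are deleted.

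\section{Horizontal graphs and the asymptotics of the monodromy}

\begin{defn}
A \emph{horizontal graph} for a meromorphic quadratic differential $q_0$ is a finite connected graph $\Gamma\subset X\setminus\{p\}$ whose vertices are zeros of $q_0$ and whose edges are horizontal saddle connections.
\end{defn}

We orient each edge $e$, and give it the coordinate $x\in(0,\ell_e)$ in which $q_0=dx^2$.

\subsection{The family of equations}
For $t>0$ consider the normalized equation
\begin{equation}\label{family}
L_{t,\phi}=\Sym^{r-1}(D+t^2q_0)+E+\sum_{j=2}^r t^{j-1}\phi_j\nabla^{r-j}.
\end{equation}
We make two assumptions.
\begin{itemize}
\item[(H1)] $E$ is a fixed meromorphic operator of order at most $r-2$. Its coefficient of $\partial^{r-j}$ is holomorphic along the open edges, with poles of order at most $j$ at the vertices.
\item[(H2)] $\phi=(\phi_2,\dots,\phi_r)$ ranges over a finite-dimensional vector space. Each $\phi_j$ is a meromorphic $j$-differential, holomorphic near $\Gamma$, and the $1$-form $\phi_j/dx^{j-1}$ is integrable on every edge.
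\end{itemize}
Linear flows on a torus are recurrent, so there is a sequence of values $t\to\infty$ along which $e^{it\ell_e}\to1$ for every edge $e$. From now on $t$ runs through such a sequence.

\subsection{The vertices}
Let $v$ be a vertex, a zero of order $m$, and let $\kappa=(m+2)/2$. Choose a coordinate $z$ at $v$ with $q_0=\kappa^2z^mdz^2$, and put $\zeta=t^{1/\kappa}z$.

Suppose $\phi_j$ vanishes to order $o_j$ at $v$. The integrability in (H2) says that $o_j+j-(j-1)\kappa>0$. Written in the coordinate $\zeta$, the term of \eqref{family} containing $\phi_j$ carries the factor $t^{-(o_j+j-(j-1)\kappa)/\kappa}$, so it tends to zero. Hence $L_{t,\phi}$ converges, locally uniformly in $\zeta\neq0$ and in $\phi$, to the \textit{model equation}
\[
L_v=\Sym^{r-1}(\partial^2+\kappa^2\zeta^m)+E_v .
\]
Here $E_v=\sum_j\epsilon_j\zeta^{-j}\partial^{r-j}$, with constant $\epsilon_j$, is the leading polar part of $E$ at $v$.

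Choose a \textit{frame} at $v$. By this we mean a basis of solutions of $L_{t,\phi}$ near $\zeta=1$, of Wronskian one and holomorphic in $\phi$, that converges to a fixed basis of solutions of $L_v$, locally uniformly in $\phi$. For instance, one can fix the initial conditions at $\zeta=1$.

Join $\zeta=1$ to each edge at $v$ by an arc of the circle $|\zeta|=1$. For an edge $e$ from $v$ to $v'$, analytic continuation then defines the \textit{transport} $G_e(t,\phi)\in\SL_r(\C)$. It takes the coordinates of a solution in the frame at $v$ to its coordinates in the frame at $v'$.

\subsection{The edges}
Let $\mu_l=i(r+1-2l)$ for $1\leq l\leq r$. Put $\Lambda=\diag(\mu_l)$ and $P(\mu)=\prod_l(\mu-\mu_l)$, so that $\Sym^{r-1}(\partial^2+1)=P(\partial)$. Define
\begin{equation}\label{theta}
\Theta_e(\phi)=\diag\Big(-\frac1{P'(\mu_l)}\sum_{j=2}^r\mu_l^{r-j}\int_e\frac{\phi_j}{dx^{j-1}}\Big)_{1\leq l\leq r}.
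\end{equation}
By Lagrange interpolation, \eqref{theta} is a linear isomorphism from the $r-1$ integrals to the traceless diagonal matrices.

\begin{prop}\label{limit}
For each edge $e$ there are invertible matrices $C_e^\pm$, independent of $\phi$, such that
\[
G_e(t,\phi)\longrightarrow C_e^+\,\exp\big(\Theta_e(\phi)\big)\,C_e^-
\]
locally uniformly in $\phi$. The matrix $C_e^-$ converts coordinates in the frame of $L_v$ to coordinates in the basis of solutions asymptotic to $e^{\mu_l\xi}$ along the ray of $e$, where $\xi=|\zeta|^\kappa$. The matrix $C_e^+$ converts coordinates in the basis of solutions of $L_{v'}$ asymptotic to $e^{-\mu_l\xi}$ along the ray of $e$ to coordinates in the frame of $L_{v'}$.
\end{prop}

\begin{proof}
Use the coordinate $\xi=tx$ on $e$, which near $v$ equals $|\zeta|^\kappa$. Put $\delta=\min(\xi,t\ell_e-\xi)$, and consider the range $\delta\geq1$.

Near $v$ we have $z=\mathrm{const}\cdot x^{1/\kappa}$. So in the coordinate $x$ the potential of $D$ is $O(x^{-2})$, the coefficient of $\partial^{r-j}$ in $E$ is $O(x^{-j})$, and $\nabla=\partial+O(x^{-1})$. Each differentiation costs a further factor $x^{-1}$. By (H2) the functions $b_j=\phi_j/dx^j$ are integrable and $O(x^{-1})$. The same holds near $v'$. In the coordinate $\xi$ the equation therefore reads
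\[
P(\partial)+t^{-1}\sum_{j=2}^r b_j(\xi/t)\,\partial^{r-j}+\big(\text{lower-order terms with coefficients }O(\delta^{-2})\big).
\]
Write it as a first-order system, and diagonalize the companion matrix of $P$ by the Vandermonde matrix of the $\mu_l$. We obtain
\begin{equation}\label{system}
\frac{dY}{d\xi}=\big(\Lambda+t^{-1}B(\xi/t)+O(\delta^{-2})\big)Y,
\end{equation}
where $B$ is linear in the $b_j$. The diagonal entries of $B$ are the first-order variations of the roots $\mu_l$ when $\sum b_j\mu^{r-j}$ is added to $P$. So the diagonal part of $B$ has integral $\Theta_e(\phi)$ over $(0,\ell_e)$.

Fix $R\geq1$, and put $Z=e^{-\xi\Lambda}Y$ on the interval $R\leq\xi\leq t\ell_e-R$. The matrices $e^{\xi\Lambda}$ are unitary, and the error term in \eqref{system} has integral $O(1/R)$. By Gronwall's inequality, the transport of $Z$ across the interval is within $O(1/R)$ of that for
\[
\frac{dZ}{dx}=e^{-tx\Lambda}B(x)e^{tx\Lambda}Z .
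\]
The coefficient here is dominated by a fixed integrable function, so the solutions are uniformly bounded and equicontinuous. By the Riemann--Lebesgue lemma the coefficient converges weakly to the diagonal part of $B$. Passing to the limit in the integral equation shows that this transport tends to $\exp\Theta_e(\phi)$. Since $e^{t\ell_e\Lambda}\to I$, the transport of $Y$ across the interval is
\begin{equation}\label{middle}
e^{-R\Lambda}\big(\exp\Theta_e(\phi)+O(1/R)+o(1)\big)e^{-R\Lambda}.
\end{equation}

For fixed $R$, the transport from the frame at $v$ to $Y(R)$ converges to the corresponding matrix $C^-(R)$ for $L_v$. Along the ray, $L_v$ has the form $dY/d\xi=(\Lambda+O(\xi^{-2}))Y$. Hence $e^{-R\Lambda}C^-(R)$ has an invertible limit $C_e^-$ as $R\to\infty$, and this limit has the stated meaning. In the same way the transport from $Y(t\ell_e-R)$ to the frame at $v'$ converges to a matrix $C^+(R)$, and $C^+(R)e^{-R\Lambda}\to C_e^+$.

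Combine these with \eqref{middle}, letting first $t\to\infty$ and then $R\to\infty$. This gives the limit for each $\phi$. All the bounds are locally uniform in $\phi$, so the convergence is locally uniform by Vitali's theorem.
\end{proof}

\noindent\textit{Remark.} If $E_v=0$, the solution of $L_v$ asymptotic to $e^{\mu_l\xi}$ is $u_+^{r-l}u_-^{l-1}$, with $u_\pm$ as in \S\ref{subdom}. Suppose moreover that $v$ is a double zero of $q_0$, and that $e$ arrives at $v$ and $e'$ leaves it along opposite rays. The four solutions $u_\pm$ of the two rays then span the four subdominant lines, which are pairwise distinct. Hence
\begin{equation}\label{cross}
C_{e'}^-C_e^+=\Sym^{r-1}(M)\quad\text{for some }M\in\SL_2(\C)\text{ with no zero entry.}
\end{equation}

\section{Proof of Theorem \ref{thm1}}

We shall arrange that every cycle of the graph passes through a long string of double zeros. The transport along such a string can be prescribed, by the following lemma.

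\subsection{Products of tori}
Let $T\subset\SL_r(\C)$ be the diagonal torus, and let $n=2r^2$.

\begin{lem}\label{tori}
Let $M_1,\dots,M_{n-1}$ be matrices of the form \eqref{cross}. Then the map
\[
T^n\to\SL_r(\C),\qquad(\tau_1,\dots,\tau_n)\mapsto\tau_1M_1\tau_2\cdots M_{n-1}\tau_n
\]
takes every value, at a point where it is a submersion.
\end{lem}

\begin{proof}
Let $Z_j$ be the Zariski closure of $TM_1T\cdots M_{j-1}T$. It is irreducible, and $Z_jM_j\subset Z_{j+1}$. Suppose that $\dim Z_j=\dim Z_{j+1}$. Then $Z_jM_j=Z_{j+1}$, so $Z_j$ is invariant under right multiplication by both $T$ and $M_jTM_j^{-1}$.

The Lie algebra of its stabilizer thus contains the traceless diagonal matrices and $M_j\Lambda M_j^{-1}$. The latter is the image, in the symmetric power, of an element of $\mathfrak{sl}_2$ whose two off-diagonal entries are non-zero. So all its entries adjacent to the diagonal are non-zero. Being normalized by $T$, the Lie algebra contains the corresponding elementary matrices, and these generate $\mathfrak{sl}_r$. Hence $Z_j=\SL_r(\C)$.

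The dimensions therefore increase strictly until the whole group is reached, and a product with $r^2$ torus factors is dominant. Write the full product as $u_1M_{r^2}u_2$, where each $u_i$ has $r^2$ torus factors. Each $u_i$ attains every element of a dense Zariski-open set $U_i$ at a point of submersion. For any $\gamma\in\SL_r(\C)$ the sets $U_1$ and $\gamma U_2^{-1}M_{r^2}^{-1}$ intersect, which proves the lemma.
\end{proof}

\subsection{The graph}
Let $F$ be given by Theorem \ref{thm3}, and let $d=14g+4k$. Choose $\varepsilon>0$ so that $F$ has no critical value $w$ with $0<|w|\leq n\varepsilon$. Put
\[
\omega=F^r\prod_{l=1}^n(F^2-l^2\varepsilon^2)\,dF,\qquad q_0=\omega^2 .
\]
The form $\omega$ is real along $F^{-1}(\R)$, and this set contains all its zeros. Take the zeros as vertices and delete the unbounded edges. The result is a horizontal graph $\Gamma$ that is a deformation retract of $X\setminus\{p\}$. The points of $A$ are vertices, and $\omega$ vanishes there to order at least $r$.

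A \textit{string} is a component of $\Gamma\cap\{0<|F|<n\varepsilon\}$. It is a smooth arc made of $n$ edges. Its $n-1$ interior vertices are double zeros of $q_0$ that do not lie in $A$.

\textit{Each component of the complement of the strings in $\Gamma$ is a tree, and each point of $A$ is a component by itself.} Indeed, this complement consists of the zeros of $F$, which are isolated in it, and of the subgraph $\{|F|\geq n\varepsilon\}$. A cycle in the latter would be essential in $X\setminus\{p\}$ and would lie in $\{\Re F\neq0\}$, contrary to Theorem \ref{thm3}(b).

\subsection{The equations}
Let $a\in A$, let $z$ be the coordinate at $a$ chosen in \S4.2, and let $\gamma_a$ be a loop around $a$. Let $\rho(\gamma_a)$ have Jordan blocks of sizes $n_1,n_2,\dots$. Write their eigenvalues as $e^{2\pi i\theta_l}$ with $l-1\leq\Re\theta_l<l$. The $\theta_l$ are distinct, and their real parts differ by less than $r$. Put
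\[
c_a=\frac1r\sum_l n_l\theta_l-\frac{r-1}2,\qquad \mathcal L_a=z^{-r}\prod_l(z\partial-\theta_l+c_a)^{n_l}.
\]
The Euler equation $\mathcal L_a$ is normalized, and its monodromy is conjugate to $e^{-2\pi ic_a}\rho(\gamma_a)$.

The loops $\gamma_a$ can be taken to be part of a free basis of $\pi_1(X^\circ)$. So there is a character $\chi$ with $\chi^r=\det\rho$ and $\chi(\gamma_a)=e^{2\pi ic_a}$ for all $a$. We first realize $\rho_0=\chi^{-1}\rho$, which takes values in $\SL_r(\C)$.

Near $a$ write $\mathcal L_a-\Sym^{r-1}(D)=\sum_j\beta_{a,j}\nabla^{r-j}$, so that $\beta_{a,j}=O(z^{-j})$. The line bundle $K^j\big((rk+2j)p-(r-j)A\big)$ has degree greater than $2g-2$, so its $H^1$ vanishes. Hence there is a $j$-differential $\beta_j$, holomorphic on $X^\circ$ and with a pole of order at most $rk+2j$ at $p$, such that $\beta_j-\beta_{a,j}=O(z^{r-j})$ at every $a\in A$. In \eqref{family} we take
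\[
E=\sum_{j=2}^r\beta_j\nabla^{r-j},\qquad \phi_j=\omega^{j-1}\eta_j ,
\]
where the $\eta_j$ range over the forms of Lemma \ref{periods}(b). Then (H1) and (H2) hold. On each edge $\phi_j/dx^{j-1}=\pm\eta_j$. By Lemma \ref{periods}(b) and \eqref{theta}, the map
\begin{equation}\label{phases}
\phi\longmapsto\big(\exp\Theta_e(\phi)\big)_e\in\prod_eT
\end{equation}
is a surjective submersion.

\subsubsection*{The singularity at $p$}
Let $s=5r^2d\leq70r^2(g+k)$. The form $\omega$ has a pole of order at most $(4r^2+r+1)d+1\leq s$. The number $\nu$ of its zeros is therefore at most $(4r^2+r+1)d+2g-1$. So $\eta_j$ has a pole of order at most $2g+\nu\leq(4r^2+r+2)d\leq s$. Also $rk+2j\leq js$. It follows that $L_{t,\phi}$ has Poincar\'e rank less than $s$ at $p$.

\subsubsection*{The singularities on $A$}
At $a\in A$ the coefficient $c_j$ of $L_{t,\phi}$ differs from that of $\mathcal L_a$ by $O(z^{r-j})$, because $\omega=O(z^r)$. So $L_{t,\phi}$ is Fuchsian at $a$. As a system for $y,(\zeta\partial)y,\dots,(\zeta\partial)^{r-1}y$ it has the form
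\[
\zeta\,\frac{dY}{d\zeta}=\big(H_a+O(\zeta^r)\big)Y,
\]
where the constant matrix $H_a$ is that of $\mathcal L_a$.

No two eigenvalues of $H_a$ differ by an integer $\geq r$. By the Frobenius method there is a unique holomorphic gauge transformation $I+O(\zeta^r)$ that removes the error term. It depends holomorphically on $\phi$, and converges as $t\to\infty$ because the coefficients do. Apply it to a fixed basis of solutions of the Euler equation in $\zeta$, of Wronskian one, and take the result as the frame at $a$. In this frame the monodromy around $a$ is a matrix $J_a$ that is \textit{independent of $t$ and $\phi$}, and is conjugate to $\rho_0(\gamma_a)$.

\subsection{Matching the monodromy}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose a root in each of the trees that make up the complement of the strings. Each string $\sigma$ extends, through the trees at its ends, to a path between two roots. Let $\widehat G_\sigma(t,\phi)\in\SL_r(\C)$ be the transport along this path.

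The surface $X^\circ$ is homotopy equivalent to $\Gamma$ with a loop attached at each point of $A$. So the monodromy of $L_{t,\phi}$ is determined by the matrices $\widehat G_\sigma$ and $J_a$. Now take the local system defined by $\rho_0$. Choose unimodular bases of its fibers at the roots, so that the monodromy around each $a\in A$ is $J_a$. This is possible since each $a$ is a root. We obtain matrices $g_\sigma\in\SL_r(\C)$, and it is enough to solve
\begin{equation}\label{match}
\widehat G_\sigma(t,\phi)=g_\sigma\qquad\text{for all strings }\sigma .
\end{equation}

By Proposition \ref{limit} the left-hand sides converge to functions of the elements $\tau_e=\exp\Theta_e(\phi)$. By \eqref{phases} these can be chosen freely. Put $\tau_e=I$ on the edges of the trees, and orient the edges of each string consistently. By \eqref{cross}, the limit of $\widehat G_\sigma$ is then a product as in Lemma \ref{tori}, multiplied on each side by a constant matrix. Different strings involve different $\tau_e$. Hence the limit of $(\widehat G_\sigma)_\sigma$ takes the value $(g_\sigma)_\sigma$ at a point $\phi_0$ where it is a submersion.

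By Lemma \ref{stable}, \eqref{match} has a solution $\phi(t)\to\phi_0$ for all large $t$ in our sequence. The equations $L=L_{t,\phi(t)}$ have monodromy $\rho_0$. Infinitely many of them are distinct, since their coefficient $c_2$ grows like $t^2$.

Finally, by Lemma \ref{periods}(a) we can add a $1$-form to $\nabla$ so as to obtain a connection on $K^{(r-1)/2}$ with monodromy $\chi$. It has at most simple poles on $A$, and a pole of order at most $2g+1\leq s$ at $p$. Let $f$ be a non-zero multivalued horizontal section. Then $y\mapsto f\,L(y/f)$ is a single-valued equation of the form \eqref{scalar}, with monodromy $\chi\rho_0=\rho$. It is holomorphic on $X^\circ$, Fuchsian on $A$, and of Poincar\'e rank less than $s$ at $p$.
\end{proof}

\section{The monodromy map and Theorem \ref{thm2}}

For $r=2$ the strings are not needed, because a graph of simple zeros already carries a coordinate chart for the monodromy.

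\subsection{Splitting multiple zeros}
The next lemma uses the deformation theory of Hubbard and Masur \cite{HM}.

\begin{lem}\label{split}
Let $q_0\in Q_n$ have poles of order exactly $2$ on $A$ and exactly $n\geq2$ at $p$. Suppose that all its zeros are vertices of a horizontal graph $\Gamma_0$ that is a deformation retract of $X^\circ$. Let $N>n$ satisfy
\begin{equation}\label{vanish}
H^0\big(X,K^2(A-(N-n-1)p)\big)=0 .
\end{equation}
Then there is $q_1\in Q_N$, arbitrarily close to $q_0$, with a horizontal graph $\Gamma$ such that:
\begin{itemize}
\item[(a)] $\Gamma$ is obtained from $\Gamma_0$ by replacing each zero of order $m$ by a tree of $m$ simple zeros. The $m+2$ horizontal directions leaving the tree correspond to those at the original zero.
\item[(b)] The map $\psi\mapsto\big(\int_e\psi/\sqrt{q_1}\big)_e$ from $Q_N$ to $\prod_e\C$ is onto, where $e$ runs over the edges of $\Gamma$.
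\end{itemize}
\end{lem}

\begin{proof}
Let $v$ be a zero of $q_0$ of order $m$. By \cite[Chapter III]{HM}, for $q\in Q_N$ near $q_0$ there is a coordinate $z_q$ on a fixed neighborhood of $v$ in which
\[
q=(z^m+\alpha_{m-2}z^{m-2}+\dots+\alpha_0)\,dz^2,
\]
and $z_q$ and the $\alpha_i$ depend holomorphically on $q$. Let $\alpha(q)$ be the list of these coefficients for all vertices. On each edge $e$ of $\Gamma_0$ mark a point near each end, and move it with $q$ by keeping its $z_q$-coordinate fixed. Let $w_e(q)$ be the integral of $\sqrt q$ between the two marked points.

\medskip
\textit{Claim. The map $q\mapsto(\alpha,w)$ is a submersion at $q_0$.}

\textit{Proof of claim.} There are $4g-4+2k+n$ zeros with multiplicity, and $\Gamma_0$ has $2g+k-1$ more edges than vertices. So the target has dimension $6g-5+3k+n$.

Let $\psi$ lie in the kernel of the derivative. Differentiating the normal form shows that near each vertex $\psi$ is the Lie derivative of $q_0$ along the holomorphic vector field $\vartheta=\dot z_q\,\partial_z$. Equivalently,
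\begin{equation}\label{lie}
d\big(\vartheta\sqrt{q_0}\big)=\frac{\psi}{2\sqrt{q_0}} .
\end{equation}
The marked points move with velocity $-\vartheta$. So the condition $\dot w_e=0$ says that continuing $\vartheta$ along $e$ by \eqref{lie} gives the field at the other end. Thus $\vartheta$ is defined on a neighborhood of $\Gamma_0$. The complement $X^\circ\setminus\Gamma_0$ is a union of punctured disks on which $q_0$ has no zeros, so \eqref{lie} extends $\vartheta$ to all of $X^\circ$.

At a point of $A$ the right-hand side of \eqref{lie} has at most a simple pole, and it has a single-valued primitive. So it is holomorphic, and $\vartheta$ vanishes there. At $p$, \eqref{lie} shows that $\vartheta$ has a pole of order at most $N-n-1$. By \eqref{vanish}, Serre duality and Riemann--Roch, such vector fields form a space of dimension $N-n-k-3g+2$. Since $\dim Q_N\geq3g-3+2k+N$, the derivative has rank at least $6g-5+3k+n$. This proves the claim.

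\medskip
Take a planar trivalent metric tree with $m$ vertices and $m+2$ infinite edges, and glue a Euclidean half-plane into each complementary region. The result is $\C$ with a differential $U(z)\,dz^2$, where $U$ is a monic centered polynomial of degree $m$ (see \cite{GW}). Its zeros are simple, and its horizontal critical graph is the tree. As $\lambda\to0^+$ the polynomial $\lambda^mU(z/\lambda)$ tends to $z^m$, and its infinite edges tend to the rays $z^{m+2}>0$.

Prescribe $\alpha$ by taking these polynomials at all vertices, with $\lambda$ small. For an edge $e$ of $\Gamma_0$, consider the infinite edge in the direction of $e$ at each of its two ends. The integral of $\sqrt q$ between the zeros from which they start is $w_e+I_e(\alpha)$, where $I_e$ depends only on $\alpha$, and $\Im I_e\to0$ as $\lambda\to0$. Prescribe $w_e=w_e(q_0)-i\Im I_e$. By the claim, some $q_1$ close to $q_0$ has these values of $(\alpha,w)$.

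The middle part of $e$ lies in a flat rectangle for $q_1$ whose height is bounded below. The two horizontal arcs coming from the trees enter it near its midline and, by the choice of $w_e$, at the same height. They therefore join to form a saddle connection. This proves (a).

For (b), note that $\frac12\int_e\psi/\sqrt{q_1}$ is the derivative of the period $\int_e\sqrt q$ at $q_1$. The map $(\alpha,w)$ is still a submersion at $q_1$. The periods of the long edges are $w_e+I_e(\alpha)$, and those of the edges of the trees depend only on $\alpha$. So it suffices to see that the $m-1$ periods of a tree are local coordinates for the $m-1$ coefficients of its polynomial.

Let $\psi$ be a polynomial of degree at most $m-2$ in the kernel of the derivative of these periods. At a simple zero, integrating \eqref{lie} from that zero gives a holomorphic $\vartheta$. As before, these fields agree along the edges, and extend to an entire vector field. By \eqref{lie} its coefficient tends to zero at infinity. Hence $\vartheta=0$ and $\psi=0$.
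\end{proof}

\subsection{Framed representations}
Let $q_1$ and $\Gamma$ be as in Lemma \ref{split}. At each vertex there are three horizontal directions, not all of which need be edges of $\Gamma$. They bound three \textit{corners}. In the universal cover, identify two corners when they lie at the two ends of an edge and on the same side of it. We call the resulting equivalence classes \textit{regions}.

Following \cite{FG}, a \textit{framing} of $\rho:\pi_1(X^\circ)\to\pslc$ is a $\rho$-equivariant map from the set of regions to $\cp$. It is \textit{generic} if it takes three different values at every vertex.

\begin{prop}\label{framed}
Suppose that $\rho$ has a generic framing, and that one of the following holds:
\begin{itemize}
\item[(i)] $\pi_1(X^\circ)$ acts freely on the regions;
\item[(ii)] $\Gamma$ is trivalent, and $\rho$ sends no peripheral loop to the identity.
\end{itemize}
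Then $\rho$ is the monodromy of \eqref{schw} for infinitely many $q\in Q_N$.
\end{prop}

\begin{proof}
Apply \S4 with $r=2$ and $E=0$ to the equations $D+t^2q_1+t\psi$, where $\psi\in Q_N$. Condition (H2) holds because the zeros on $\Gamma$ are simple.

At each vertex the projectivized solution space of the model equation has three distinct marked points, namely the subdominant lines of the three corners. For an edge $e$ from $v$ to $v'$, let $\mathbb T_e\cong\C^*$ be the set of projective maps between the spaces at $v$ and $v'$ that match the marked points on the left of $e$, and also those on its right. Put $\mathbb T=\prod_e\mathbb T_e$. By Proposition \ref{limit} and \S\ref{subdom}, the limiting transport along $e$ lies in $\mathbb T_e$. Since
\[
\Theta_e(\psi)=\diag\big(\tfrac i2,-\tfrac i2\big)\int_e\frac{\psi}{\sqrt{q_1}},
\]
Lemma \ref{split}(b) shows that the limiting transports define a surjective submersion $Q_N\to\mathbb T$.

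A point of $\mathbb T$, together with an identification of the space at a base vertex with $\cp$, determines a representation with a generic framing. Conversely, every such pair arises exactly once, because a unique M\"obius map takes one triple of distinct points to another. This correspondence is holomorphic in both directions; it is the Fock--Goncharov chart of $\Gamma$. Let
\[
\Pi:\pslc\times\mathbb T\longrightarrow\Hom(\pi_1(X^\circ),\pslc)
\]
be the map that forgets the framing.

In case (i), a framing is a free choice of one point of $\cp$ for each orbit of regions, and genericity is an open condition. So $\Pi$ is a submersion. In case (ii), $\Gamma$ has $3(2g+k-1)$ edges, so the source and target of $\Pi$ have the same dimension. The regions correspond to the lifts of the punctures, and a framing chooses a fixed point for the monodromy around each puncture. Hence $\Pi^{-1}(\rho)$ is finite.

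In either case, pick a point of $\Pi^{-1}(\rho)$, and a $\psi_0\in Q_N$ over its component in $\mathbb T$. Restrict $\psi$ to a small submanifold through $\psi_0$ that maps biholomorphically onto an open subset of $\mathbb T$. Regard the monodromy of $D+t^2q_1+t\psi$ as a function of $\psi$ and of a conjugating element of $\pslc$. It converges locally uniformly to $\Pi$. By Lemma \ref{stable} it takes the value $\rho$ for all large $t$, with $\psi$ near $\psi_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\begin{proof}[Proof of (a)]
Let $F$ be given by Theorem \ref{thm3}, and let $q_0=dF^2$. It has a pole of order $n\leq28g+2$. The bounded edges of $F^{-1}(\R)$ form a graph $\Gamma_0$ as in Lemma \ref{split}. For $N=32g$ we have $N-n-1>4g-4$, so \eqref{vanish} holds.

The regions of the resulting graph $\Gamma$ correspond to the lifts of the sheets of $F$. The sheets are simply connected, so $\pi_1(X^\circ)$ acts freely on the regions. Since $F$ is injective on each sheet, the sectors at a critical point of $F$ belong to pairwise different sheets. Hence the three regions at a vertex of $\Gamma$ lie in three different orbits.

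For any $\rho$, genericity of a framing therefore amounts to finitely many conditions $z_i\neq\rho(\gamma)z_j$ with $i\neq j$, where $z_i$ is the point chosen for the $i$-th orbit. These can be satisfied, and Proposition \ref{framed}(i) applies.
\end{proof}

\begin{proof}[Proof of (b)]
By Strebel's theorem \cite[\S23]{Str}, there is a differential $q_0\in Q_2$ with double poles at all points of $A\cup\{p\}$ whose horizontal critical graph is compact and cuts $X^\circ$ into punctured disks. We apply Lemma \ref{split} with $n=2$.

Condition \eqref{vanish} says that no non-zero section of $K^2(A)$ vanishes to order $N-3$ at $p$. This bundle has degree $4g-4+k$, so the condition always holds for $N=4g+k$. Its space of sections has dimension $3g-3+k$. So for $N=3g+k$ the condition fails only at the finitely many zeros of the Wronskian of a basis. This is the finite set in the statement.

The resulting graph $\Gamma$ is trivalent. Let $\rho$ be faithful, and frame it by choosing a fixed point for the monodromy around each puncture. The stabilizers of two different regions generate a non-abelian free group. Its image fixes no point of $\cp$, since the stabilizer of a point in $\pslc$ is solvable. So the framing is generic, and $\rho$ is realized by Proposition \ref{framed}(ii).

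Faithful representations exist, so the morphism $\Pi$ has a non-empty finite fiber. It is therefore dominant, and its image contains a non-empty Zariski-open set. Remove from this set the representations that kill a peripheral loop, which form a proper closed subvariety. Proposition \ref{framed}(ii) applies to what remains.
\end{proof}

\begin{proof}[Proof of (c)]
If $N<3g+k$, then $\dim Q_N\leq6g-4+3k$ by Riemann--Roch. The representations that occur are the image of a holomorphic map from $\pslc\times Q_N$, which has dimension at most $6g+3k-1$. The space $\Hom(\pi_1(X^\circ),\pslc)$ has dimension $6g+3k$, so this image has measure zero.
\end{proof}

\noindent\textit{Remark.} In (a) the differentials $t^2q_1+t\psi$ have a pole of order at least three at $p$ for large $t$. The grafting theorem of \cite{GM1} therefore applies to them. Thus \textit{any} once-punctured Riemann surface of genus $g\geq 1$ and \textit{any} monodromy can be obtained together, by grafting a crowned hyperbolic surface with at most $32g-2$ boundary cusps.

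\end{document}
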